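\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{slashed}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rq}[Th]{Remark}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Ab}{\underline{A}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}

\title{Global solutions and Price's law for the massless Boltzmann equation on subextremal Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the vacuum is globally stable for the massless Boltzmann equation outside any subextremal Kerr black hole, up to and including the event horizon. The cross section is bounded, which includes hard balls, and the statistics may be classical or quantum. The data need not be symmetric or compactly supported. We obtain pointwise decay estimates on the velocity averages and show that the solutions scatter.

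We then compute the leading late-time term of these solutions. At every fixed point of space, the particle current behaves like $t^{-8}$ and the energy-momentum tensor like $t^{-10}$, so that our decay rates are optimal. These tails are a nonlinear effect. They are carried by soft particles, which collisions near null infinity send back to the black hole.
\end{abstract}

\section{Introduction}

This article is concerned with the long time behavior of a collisional gas of massless particles around a rotating black hole. We normalize the mass of the black hole to $1$, we fix its rotation parameter $|a|<1$ and we set
$$ \Delta:=r^2-2r+a^2, \qquad \Sigma:=r^2+a^2\cos^2\theta, \qquad r_+:=1+\sqrt{1-a^2}.$$
In ingoing coordinates $(v,r,\omega)$, with $\omega=(\theta,\varphi)\in\Sp^2$, the Kerr metric is given by
\begin{equation}\label{metric}
\Sigma\, g^{-1}(p,p)=\Delta p_r^2+2\big((r^2+a^2)p_v+ap_\varphi\big)p_r+p_\theta^2+\frac{(p_\varphi+a\sin^2\theta\, p_v)^2}{\sin^2\theta},
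\end{equation}
and $-\partial_r$ is future directed. We use the time, the retarded time and the weights
$$ t:=v-r, \qquad u:=t-r-4\log r, \qquad \tau_-:=\sqrt{1+u^2}, \qquad \tau_+:=\sqrt{1+v^2}.$$
Let $\PP$ be the bundle of nonzero future directed null vectors over $\{t\geq0,\ r\geq r_+\}$. Its fibers $\PP_x$ carry the measure $d\mu$, equal to $d^3p/p^0$ in an orthonormal frame. The massless Boltzmann equation is
\begin{equation}\label{Bol}
\mathbf{X}(f)=Q^+(f)-\nu(f)f,
\end{equation}
where $\mathbf{X}$ generates the geodesic flow and
\begin{align*}
Q^+(f)(p)&:=\int_{\PP_x}\int_{\Sp^2}\s\,\sigma(\s,\Theta)\,f(p')f(q')\,(1+\vartheta f(p))(1+\vartheta f(q))\,d\n\, d\mu(q),\\
\nu(f)(p)&:=\int_{\PP_x}\int_{\Sp^2}\s\,\sigma(\s,\Theta)\,f(q)\,(1+\vartheta f(p'))(1+\vartheta f(q'))\,d\n\, d\mu(q).
\end{align*}
In these formulas,
\begin{itemize}
\item $\s:=-2g(p,q)$. In a rest frame of $p+q$, we have $p'=\frac{\sqrt{\s}}{2}(1,\n)$ and $q'=\frac{\sqrt{\s}}{2}(1,-\n)$, and $\Theta$ is the angle between $p$ and $p'$.
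\item The cross section $\sigma:\R_+\times[0,\pi]\to\R_+$ is continuous and bounded. Hard balls correspond to a constant $\sigma$.
\item $\vartheta=0$ for classical particles, $\vartheta=1$ for bosons and $\vartheta=-1$ for fermions.
\end{itemize}
A solution is a continuous function $f:\PP\to\R_+$ which satisfies \eqref{Bol}, in integrated form, along every null geodesic. Its particle current and its energy-momentum tensor are
$$N^\alpha[f]:=\int_{\PP_x}p^\alpha f\,d\mu, \qquad T^{\alpha\beta}[f]:=\int_{\PP_x}p^\alpha p^\beta f\,d\mu.$$
We measure $p$ by its components relative to the two principal null directions,
$$A:=g(p,\partial_r), \qquad \Ab:=-\frac{1}{r^2}\,g\big(p,\,2(r^2+a^2)\partial_v+2a\partial_\varphi+\Delta\partial_r\big), \qquad \e:=A+\Ab.$$
The quantities $A$ and $\Ab$ are nonnegative. They are the outgoing and the ingoing parts of the local energy $\e$, which is comparable to $p^t$.

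Our first result is the stability of the vacuum.

\begin{Th}\label{th1}
Let $|a|<1$ and let $k\geq8$ be an integer. There exists $\epsilon_0>0$, depending only on $a$, $k$ and $\sup\sigma$, with the following property. Let $0<\epsilon\leq\epsilon_0$ and let $f_0$ be a continuous function on $\PP\cap\{t=0\}$ such that
\begin{equation}\label{data}
0\leq f_0\leq\frac{\epsilon}{r^2(1+r^2\e)^k}.
\end{equation}
Then \eqref{Bol} has a global solution $f$ with data $f_0$. It is the only solution for which $(1+\e)^4f$ is bounded on bounded time intervals, and the following estimates hold.
\begin{itemize}
\item Boundedness: $0\leq f\lesssim\epsilon$ on $\PP$.
\item Decay of the velocity averages: for all integers $i,j\geq0$ with $i+j\leq k-6$,
\begin{equation}\label{decay}
\forall\, t\geq0,\ r\geq r_+, \qquad \int_{\PP_x}A^i\Ab^jf\,d\mu\ \lesssim\ \frac{\epsilon}{\tau_-^{4+2i}\,\tau_+^{2+2j}}.
\end{equation}
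\item Scattering: there exists a function $f_\infty$, constant along the null geodesics, such that $|f-f_\infty|\lesssim\epsilon^2(1+t)^{-1}$ on $\PP$.
\end{itemize}
\end{Th}

For bounded $r$, \eqref{decay} gives $N[f]=O(t^{-8})$ and $T[f]=O(t^{-10})$. Our second result identifies the leading terms. Let $\PP_{\rm in}$ be the set of the $(x,p)$ whose geodesic satisfies $r\to\infty$ as $t\to-\infty$. On this set, we write $\omega_{\rm in}:=\lim_{t\to-\infty}\omega$. Let also $E:=-p_v$ be the conserved energy.

\begin{Th}\label{th2}
In the setting of Theorem \ref{th1}, assume that $r^2f_0\to0$ uniformly as $r\to\infty$. There exists a continuous function $\Psi:(0,\infty)\times\Sp^2\to\R_+$, given by \eqref{defPsi}, such that the stationary Vlasov field $f_{\rm st}:=\Psi(E,\omega_{\rm in})\one_{\PP_{\rm in}}$ has the following properties.
\begin{itemize}
\item For all $r\geq r_+$ and $\omega\in\Sp^2$,
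$$\lim_{t\to\infty}t^8N[f](t,r,\omega)=N[f_{\rm st}](r,\omega), \qquad \lim_{t\to\infty}t^{10}\,T[f](t,r,\omega)=T[f_{\rm st}](r,\omega).$$
\item Suppose that $\sigma(0,\cdot)>0$ and that $f_0>0$ at one point whose geodesic escapes to infinity in the future. Then both limits are nonzero at every $(r,\omega)$, including on the event horizon.
\end{itemize}
\end{Th}

\begin{Rq}
Both theorems apply if $0\leq f_0\leq\epsilon\, r^{-18}(1+\e)^{-8}$. The data need not vanish near $p=0$, near the trapped set, in the ergoregion or on the horizon.
\end{Rq}

\begin{Rq}
The tails of Theorem \ref{th2} appear even for compactly supported data. Without collisions, the velocity averages of such solutions decay exponentially for bounded $r$, see \cite{Velozo,Weis} for the Schwarzschild case. Thus collisions change the decay law, however small the data are.
\end{Rq}

\begin{Rq}
The metric is fixed throughout. We do not treat the coupling with the Einstein equations, unbounded cross sections or the extremal case $|a|=1$, for which the proof of Lemma \ref{redshift} fails.
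\end{Rq}

We are not aware of an earlier global existence theorem for the Cauchy problem for the Boltzmann equation on a black hole spacetime, even for $a=0$. Local existence on a curved background, with a bounded cross section, goes back to Bichteler \cite{Bich}. Global solutions near the vacuum were constructed by Illner-Shinbrot \cite{IS} for the classical equation. For massive particles in Minkowski spacetime, they were obtained by Glassey \cite{Glassey}, Strain \cite{Strain} and, recently, Hu-Liu-Peng-Zhou \cite{HLPZ}. In the massless case, Lee-Nungesser-Stalker-Tod \cite{LNST} studied the spatially homogeneous problem. The closest result to ours is due to Strain-Taylor-Velozo Ruiz \cite{STV}. For massless hard balls on FLRW spacetimes with spatial topology $\mathbb{T}^3$, they proved the stability of the Maxwell-J\"uttner equilibria and, when the expansion is fast enough, of the vacuum.

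On black holes, the known decay results concern collisionless matter. Andersson-Blue-Joudioux \cite{ABJ} proved an integrated decay estimate for massless Vlasov fields on very slowly rotating Kerr spacetimes. For Schwarzschild and Reissner-Nordstr\"om spacetimes we refer to \cite{BigSch,BVR,Weis}, and for the spherically symmetric Einstein-massless Vlasov system to \cite{Velozo}. Theorem \ref{th2} is a kinetic counterpart of Price's law for waves \cite{Price}, established on Kerr in \cite{AAG,Hintz}. For wave equations, Luk-Oh \cite{LukOh} showed that nonlinear terms near null infinity can determine the tail.

\subsection*{Main difficulties}

As in \cite{IS}, we look for a pointwise majorant which is reproduced by Duhamel's formula. In flat space, one builds it from quantities conserved by both the free flow and the collisions. On Kerr, the conserved energy $E$ changes sign in the ergoregion. Moreover, there is no boost or conformal symmetry from which time decay could be read.

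Weights preserved by the flow were used for Vlasov fields in \cite{FJS}. We rely on the way they replace the Lorentz boosts in \cite[Section 2.1]{BigVF}: in Minkowski spacetime, $t-x\cdot p/|p|$ and the angular momenta give decay in $t-r$ and angular concentration, and the Morawetz weight controls the ingoing component of $p$. Our versions of these weights are
\begin{equation}\label{weights}
y:=\tau_-^2A+\tau_+^2\Ab, \qquad z:=\sqrt{y/\e}, \qquad W:=1+y.
\end{equation}
Far from the black hole, they are preserved up to bounded factors. Furthermore, $y$ is linear in $p$, so that it is a collision invariant. It is a multiple of the energy measured by a suitable observer, and we estimate the collision operator in the frame of this observer.

Close to the black hole, $y\sim t^2\e$ grows along trapped geodesics, where $f$ does not decay in general. We show that the loss only occurs on an explicit set $\BB$, whose trace on \emph{each} fiber $\PP_x$ is exponentially small. For this, we describe trapping by the smallness of a resultant and we apply a sublevel set estimate for polynomials.

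Finally, a very energetic particle is barely deflected by a collision. The gain term then only sees the smallness of $\BB$ at the cost of some powers of $W$. We compensate for this by propagating a second bound, which has three more powers of $W$ but no decay in time.

\subsection*{Basic notations}

Implicit constants, as well as the constants $c,C>0$, depend only on $a$, $k$ and $\sup\sigma$ unless otherwise stated. We write $X\sim Y$ if $X\lesssim Y\lesssim X$. Vectors and covectors are identified through $g$. For $t\geq0$,
\begin{equation}\label{taus}
r\leq\tau_+, \qquad 1+t\leq\tau_+, \qquad \tau_-\lesssim z\lesssim\tau_+\lesssim r\tau_-,
\end{equation}
where we used that $z^2$ is a convex combination of $\tau_-^2$ and $\tau_+^2$. We also set
$$\lambda:=(1+\max(u,0))^2, \qquad n:=k-3\geq5.$$
With $L:=p_\varphi$ and $\Lambda:=L-aE\sin^2\theta$, let
$$\slashed{p}:=p_\theta\,d\theta+\Lambda\,d\varphi\in T^*_\omega\Sp^2, \qquad K:=|\slashed{p}|^2, \qquad P(r):=(r^2+a^2)E-aL, \qquad B:=r^2\Ab.$$
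These quantities are smooth on the axis. The functions $E$, $L$ and $K$ are constant along null geodesics \cite{Carter}. We have $A=p_r$ and $B=2P-\Delta A$, and \eqref{metric} reads $\Sigma g(p,p)=K-AB$. Since $P=\Sigma E-a\Lambda$, null vectors satisfy
\begin{equation}\label{shell}
K=AB, \qquad |\Lambda|\leq\sqrt{AB}\leq r\e, \qquad 2\Sigma E=\Delta A+B+2a\Lambda.
\end{equation}
A dot denotes the derivative $\Sigma\mathbf{X}$, and the corresponding parameter along a geodesic is called Mino time. Once a geodesic is fixed, $Y(s)$ denotes the value of a quantity $Y$ on this geodesic at time $t=s$.

Finally, we parametrize $\PP_x$ by
\begin{equation}\label{defxi}
\xi:=\Big(\frac{2\tau_-\tau_+}{r}\slashed{p},\ \tau_-^2A-\tau_+^2\Ab\Big)\in T_\omega^*\Sp^2\times\R\simeq\R^3, \qquad\text{and we set}\qquad b:=\frac{2\tau_-\tau_+\sqrt\Sigma}{r}\sim\tau_-\tau_+.
\end{equation}
The map $p\mapsto(y,\xi)$ is linear and $|\xi|^2-y^2=b^2g(p,p)$ for every vector $p$. Hence $b^{-1}(y,\xi)$ are the components of $p$ in an orthonormal frame, and on $\PP_x$ we have
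\begin{equation}\label{measure}
|\xi|=y, \qquad d\mu=b^{-2}\,\frac{d\xi}{|\xi|}.
\end{equation}
The norms $\|\cdot\|_4$ and $\|\cdot\|_\infty$ are taken on a fixed fiber, with respect to $d\xi$.

\subsection*{Structure of the paper}

Section \ref{sec2} describes the evolution of the weights along the null geodesics. In Section \ref{sec3} we define the exceptional set $\BB$ and estimate its size. Section \ref{sec4} is devoted to the collision operator. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{sec5} and \ref{sec6}.

\section{Weights almost preserved by the geodesic flow}\label{sec2}

\subsection{Null geodesics and the red-shift}

Hamilton's equations for $\frac12(\Delta A^2-2PA+K)$ give, with $\zeta:=2rE-(r-1)A$,
\begin{equation}\label{ham}
\dot r=\Delta A-P=\frac{\Delta A-B}{2}, \quad \dot v=(r^2+a^2)A+a\Lambda, \quad \dot A=\zeta A, \quad \dot B=-\zeta B, \quad |\dot\omega|\leq\sqrt K+A.
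\end{equation}
In terms of the polynomial $V(r):=P(r)^2-\Delta K$, they imply
\begin{equation}\label{radial}
\dot r^2=V(r), \qquad \ddot r=\tfrac12V'(r)=2rEP-(r-1)K.
\end{equation}

\begin{Lem}\label{basic}
For $r\geq r_+$, we have
$$\dot t\sim r^2\e, \qquad \dot u\sim A+B, \qquad 2E=\e+O(\e/r), \qquad \e\sim A+|E|.$$
In particular $p^t\sim\e$, $du/dt\gtrsim\Ab/\e$, and $\lambda$ is nondecreasing along the flow. Moreover, a null geodesic through a point of $\{r\geq r_+\}$ extends to all earlier times $t\in\R$ and stays in $\{r\geq r_+\}$ at these times.
\end{Lem}
\begin{proof}
By \eqref{ham},
$$\dot t=\tfrac12(r^2+2r+a^2)A+\tfrac12B+a\Lambda, \qquad \dot u=\Big(4-\frac{2a^2}{r}\Big)A+\Big(1+\frac2r\Big)B+a\Lambda.$$
The first two estimates follow from $|a\Lambda|\leq A+B/4$ and $r>1$. The third one follows from \eqref{shell}. So does the inequality $B\leq2\Sigma|E|+2A+B/2$, which yields the fourth.

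At $r=r_+$ we have $\dot r=-B/2\leq0$. If equality holds, then $r=r_+$ and $B=0$ along the whole geodesic, by \eqref{ham}. A geodesic therefore cannot leave $\{r\geq r_+\}$ towards the past. Since $|dr/dt|+|d\log\e/dt|\lesssim1$ by \eqref{ham}, it stays in a compact part of the phase space on bounded time intervals.
\end{proof}

The next lemma expresses the red-shift effect \cite{DR} at the level of geodesics. See \cite{Sbierski} for the relation between such bounds and the energy of waves.

\begin{Lem}\label{redshift}
Let $C_0:=4r_+/(r_+-1)$. If $A\geq C_0|E|$, then $\dot A\leq-\frac12(r_+-1)A^2$. Consequently, along every null geodesic,
$$\forall\, s\leq t, \qquad \e(t)\lesssim\e(s).$$
\end{Lem}
\begin{proof}
If $A\geq C_0|E|$, then $2rE\leq\frac12(r-1)A$, which gives the first claim. Hence $A(t)\leq\max(A(s),C_0|E|)$, and we conclude with $\e\sim A+|E|$.
\end{proof}

\subsection{The far region}

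\begin{Lem}\label{far}
There exists $R_0>r_+$ such that, for every null geodesic, the following holds.
\begin{enumerate}
\item In the region $r\geq R_0$, we have $E\sim\e$, and $\chi:=\dot r/(rE)$ satisfies $d\chi/dt\sim1$ and $|\chi|\lesssim r$.
\item The set of times at which $r\leq R_0$ is an interval, possibly empty.
\item On any time interval where $r\geq R_0$, we have $\int r^{-3/2}dt\lesssim1$.
\end{enumerate}
\end{Lem}
\begin{proof}
For large $r$, Lemma \ref{basic} gives $E\sim\e$, and then $|\chi|\lesssim r$. By \eqref{radial},
$$r^2E\dot\chi=r\ddot r-\dot r^2=r^4E^2-(P-r^2E)^2-(r-a^2)K.$$
As $|P-r^2E|+\sqrt K\lesssim r\e$, the right hand side equals $r^4E^2(1+O(1/r))$. Thus $\dot\chi\sim\dot t$ if $R_0$ is large enough. During an excursion in $\{r>R_0\}$ which starts and ends at $r=R_0$, the increasing function $\chi$ would go from a nonnegative to a nonpositive value. This is impossible, which proves the second point. Finally, $\int r^{-3/2}dt\lesssim\int_\R(1+|\chi|)^{-3/2}d\chi$.
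\end{proof}

\begin{Pro}\label{preserved}
Consider a null geodesic and an interval of nonnegative times on which $r\geq R_0$. For all $s,t$ in this interval,
$$\e(s)\sim\e(t), \qquad y(s)\sim y(t), \qquad z(s)\sim z(t).$$
\end{Pro}
\begin{proof}
Since $\e\sim E$, we only have to study $y$. Lemma \ref{basic} gives $\zeta=r\Ab+O(\e)$. Together with \eqref{ham} and \eqref{shell}, this yields
\begin{align*}
\dot A&=rA\Ab+O(\e A), & \dot u&=r^2\Ab+O\big(A+r\Ab+r\sqrt{A\Ab}\big),\\
\dot{\Ab}&=-rA\Ab+O(\e\Ab), & \dot v&=r^2A+O\big(A+r\sqrt{A\Ab}\big).
\end{align*}
We insert these relations in $\dot y=2u\dot uA+2v\dot v\Ab+\tau_-^2\dot A+\tau_+^2\dot{\Ab}$. All the error terms are $O(\e y)$. Indeed, by \eqref{taus},
$$|u|A^2\leq\e y, \qquad |u|rA\sqrt{A\Ab}\leq A\tau_-\tau_+\sqrt{A\Ab}\leq\e y, \qquad (|u|r+v)A\Ab+vr\Ab\sqrt{A\Ab}\lesssim\e\,\tau_+^2\Ab.$$
The main terms add up to
$$rA\Ab\,(u+v)(2r+u-v)=-4r\log r\,(u+v)A\Ab=O(\e y\log r).$$
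Dividing by $y\dot t$, we find $|d\log y/dt|\lesssim r^{-2}(1+\log r)\lesssim r^{-3/2}$. Lemma \ref{far} concludes the proof.
\end{proof}

In the near region, we simply have
\begin{equation}\label{near}
\forall\, t\geq0,\ r\leq R_0, \qquad \tau_-\sim\tau_+\sim z\sim\sqrt\lambda\sim1+t.
\end{equation}
This gives a first weight which is almost monotone along all the geodesics.

\begin{Pro}\label{mono1}
Along every null geodesic and for $0\leq s\leq t$, we have $(W/\lambda)(t)\lesssim(W/\lambda)(s)$.
\end{Pro}
\begin{proof}
By Lemma \ref{far}, $[s,t]$ is the union of at most three intervals, on each of which $r\geq R_0$ or $r\leq R_0$. In the first case, use Proposition \ref{preserved} and the monotonicity of $\lambda$. In the second case, $W/\lambda\sim\lambda^{-1}+\e$ by \eqref{near}, and Lemma \ref{redshift} applies.
\end{proof}

\section{The loss caused by the trapped geodesics}\label{sec3}

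\subsection{Geodesics staying close to the black hole}

Let $D=D(E,L,K)$ be the resultant of $V$ and $V'$, considered as polynomials of formal degrees $4$ and $3$. It is a $7\times7$ determinant whose entries are quadratic forms in $p$. It is therefore homogeneous of degree $14$ in $p$, and it is constant along the null geodesics. We will use two standard properties of resultants.
\begin{itemize}
\item $D\neq0$ if and only if $E\neq0$ and $V$ has four distinct complex roots.
\item $D=V_1V+V_2V'$, where $V_1$ and $V_2$ are polynomials in $(r,E,L,K)$.
\end{itemize}
The following dichotomy is a quantitative form of the instability of trapping on Kerr, for which we refer to \cite{DRSR,Dyatlov}. We give a direct proof.

\begin{Pro}\label{dicho}
There exists $c_0>0$ such that any null geodesic satisfying $r\leq R_0$ on $[t_1,t_2]\subset\R$ obeys at least one of the estimates
\begin{equation}\label{alt}
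\e(t_2)\lesssim e^{-c_0(t_2-t_1)}\e(t_1), \qquad\qquad |D|\lesssim e^{-c_0(t_2-t_1)}\e(t_2)^{14}.
\end{equation}
\end{Pro}
\begin{proof}
The quantity $I:=|E|+\sqrt K$ is conserved, and $|L|\leq I\lesssim\e$ for $r\leq R_0$. By Lemma \ref{redshift}, there is $t_*\in[t_1,t_2]$ such that $A>C_0I$ on $[t_1,t_*)$ and $A\leq C_0I$ on $(t_*,t_2]$. On the first interval, $\dot t\sim\e\sim A$, so that $d\log A/dt\leq-c$. If $t_*-t_1\geq(t_2-t_1)/2$, this and $\e(t_2)\lesssim\e(t_*)$ give the first estimate.

Otherwise we work on $[t_*,t_2]$, where $\e\sim I$. By homogeneity we may suppose that $I=1$. Then $\dot t\sim1$, and it is enough to prove that, if $D\neq0$, the Mino length of this interval is $\lesssim1+\log_+(1/|D|)$.

\smallskip
\emph{Step 1: the turning points.} Consider any null vector with $I=1$ and $\dot r=0$, that is $\Delta A=B=P$. If $B=0$, then \eqref{shell} gives $K=E=0$, which is excluded. Hence $r>r_+$, $P>0$ and $K=P^2/\Delta$. It follows that
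$$\ddot r=\frac{(r-1)P}{\Delta}\,U(r), \qquad\text{where}\qquad U(r):=\frac{2r\Delta}{r-1}E-P(r).$$
If $\ddot r\geq0$ at such a point, then $U\geq0$ there, so that $E>0$. In that case, since $\Delta<(r-1)^2$,
\begin{equation}\label{Uprime}
U'(r)=2E\Big(r-\frac{\Delta}{(r-1)^2}\Big)>0 \qquad\text{on }[r_+,\infty).
\end{equation}
We draw two consequences. First, if $\dot r=\ddot r=0$, then $P=2r\Delta E/(r-1)$ and
$$V''=8r^2E^2+4EP-2K=8rE^2\Big(r-\frac{\Delta}{(r-1)^2}\Big)>0.$$
The set $\{r\leq R_0,\ I=1,\ A\leq C_0\}$ is compact modulo time translations. So there is $c_1>0$ such that, on this set,
\begin{equation}\label{hyp}
\max(\dot r^2,\ddot r^2)\leq c_1\quad\Longrightarrow\quad V''(r)\geq c_1.
\end{equation}
Second, a geodesic with $D\neq0$ has at most one turning point. Indeed, $\ddot r\neq0$ at its turning points, so two consecutive ones would be a minimum $r_1$ and a maximum $r_2>r_1$. Then $U(r_1)>0>U(r_2)$, which contradicts \eqref{Uprime}.

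\smallskip
\emph{Step 2: the length of the interval.} Suppose that $D\neq0$. The functions $\ddot r$, $\dot r^2-c_1$ and $\ddot r^2-c_1$ are nonzero polynomials in $r$ of degree at most $6$. By Step 1, we can cut $[t_*,t_2]$ into a bounded number of intervals inside which these functions and $\dot r$ have constant signs.
\begin{itemize}
\item If $\dot r^2\geq c_1$ on such an interval, its Mino length is $O(1)$ since $r$ is bounded.
\item If $\ddot r^2\geq c_1$, the same holds since $\dot r$ is bounded.
\item Otherwise \eqref{hyp} applies. The derivative of $\ddot r$ is $\frac12V''\dot r$, so $Y:=|\dot r|+|\ddot r|$ satisfies
$$\dot Y=\mathrm{sgn}(\dot r\ddot r)\big(|\ddot r|+\tfrac12V''|\dot r|\big).$$
Thus $Y$ is monotone and $|\dot Y|\geq cY$. Moreover $|D|\lesssim|V|+|V'|\lesssim Y\lesssim1$. The Mino length is then $\lesssim1+\log_+(1/|D|)$. \qedhere
\end{itemize}
\end{proof}

\subsection{The exceptional set}

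\begin{Def}
For a small constant $\eta>0$, which is fixed in the next proof, let
$$\BB:=\big\{y\leq e^{-\eta\tau_-}\big\}\cup\big\{|D|\leq e^{-\eta\tau_-}\e^{14}\big\}\subset\PP.$$
\end{Def}

\begin{Pro}\label{mono2}
If a null geodesic is not in $\BB$ at time $t$, then
$$\forall\, s\in[0,t], \qquad (z^{-2}W^{-n})(s)\lesssim(z^{-2}W^{-n})(t).$$
\end{Pro}
\begin{proof}
By Proposition \ref{preserved}, we may suppose that the part $[t_1,t_2]$ of $[s,t]$ where $r\leq R_0$ is not empty. The same proposition shows that the values of $\e$, $y$ and $z$ at $s$ are comparable to their values at $t_1$, and that their values at $t$ are comparable to those at $t_2$. Let $T_0\geq1$ be a large constant. If $t_2\leq\max(2t_1,T_0)$, then \eqref{near} and Lemma \ref{redshift} give $z(t)\lesssim z(s)$ and $y(t)\lesssim y(s)$, which implies the result.

Otherwise $t_2-t_1\geq t_2/2$ and $t_2\geq T_0$. We have $\tau_-(t)\lesssim z(t)\lesssim t_2$, with constants independent of $T_0$. We can thus fix $\eta$ so that $\eta\tau_-(t)\leq c_0t_2/8$. If $T_0$ is large enough, the second estimate of \eqref{alt} would imply $|D|\leq e^{-\eta\tau_-(t)}\e(t)^{14}$, which is excluded. So the first one holds. Since $y(t)>e^{-\eta\tau_-(t)}$, we have $W(t)\leq2e^{\eta\tau_-(t)}y(t)$, and then
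$$W(s)\geq y(s)\gtrsim t_2^{-2}e^{c_0t_2/2}\,y(t)\gtrsim e^{c_0t_2/4}\,W(t)\gtrsim z(t)^2W(t).$$
As $z\geq1$ and $n\geq1$, this concludes the proof.
\end{proof}

To estimate the size of $\BB$, we use the following form of the Brudnyi-Ganzburg inequality \cite{BG}. If $\Pi\neq0$ is a real polynomial of degree at most $d$ on $\R^2$ and $\mathcal{D}$ is a disc, then
\begin{equation}\label{remez}
\forall\,\delta>0, \qquad \big|\{w\in\mathcal D\,:\,|\Pi(w)|\leq\delta\}\big|\leq8\,|\mathcal D|\Big(\frac{\delta}{\sup_{\mathcal D}|\Pi|}\Big)^{1/d}.
\end{equation}

\begin{Pro}\label{small}
On every fiber $\PP_x$, we have $D\neq0$ almost everywhere and
$$\|W^{-1}\one_\BB\|_4\lesssim e^{-c\tau_-}.$$
\end{Pro}
\begin{proof}
We discard the single direction $A=0$ and we set $w:=\slashed p/A$. Let $(w_1,w_2)$ be its components in the basis $(d\theta,\sin\theta\,d\varphi)$, or in a limit of such bases on the axis. By \eqref{shell},
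$$\frac K{A^2}=|w|^2, \qquad \frac EA=\frac{\Delta+|w|^2+2aw_2\sin\theta}{2\Sigma}, \qquad \frac LA=w_2\sin\theta+a\sin^2\theta\,\frac EA, \qquad \frac\e A=1+\frac{|w|^2}{r^2}.$$
Hence $D=A^{14}\Pi_{r,\theta}(w)$, where $\Pi_{r,\theta}$ is a polynomial of degree at most $28$. Its coefficients are continuous functions of $(r,\theta)$ on the compact set $[r_+,\infty]\times[0,\pi]$, with $E/A=1/2$ at $r=\infty$.

Let us check that no $\Pi_{r,\theta}$ vanishes identically. For $E=1$, $L=0$ and $K$ large, the polynomial $V=(r^2+a^2)^2-K\Delta$ is positive at $1$ and near $\pm\infty$, and negative at $-1$ and $3$. It then has four distinct roots, so that $K\mapsto D(1,0,K)$ is a nonzero polynomial. It is thus enough to show that $K/E^2$ takes infinitely many values on $\{L=0\}$.
\begin{itemize}
\item If $r<\infty$, take $E=1$, $L=0$ and $A$ close to $1$. The null condition reads $K=A(2(r^2+a^2)-\Delta A)$. The right hand side is a nonconstant polynomial in $A$ and is larger than $a^2\sin^2\theta$, so the condition can be solved for $p_\theta$.
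\item If $r=\infty$, take $w_2=-\frac a2\sin\theta$ and let $w_1$ vary.
\end{itemize}
By compactness, $\sup_{|w|\leq1}|\Pi_{r,\theta}|\geq c$ uniformly in $(r,\theta)$.

Now let $\kappa:=\tau_+/(r\tau_-)$, so that $\tau_-^{-1}\leq\kappa\lesssim1$ by \eqref{taus}. We have $\xi=\tau_-^2A\,(2\kappa w,1-\kappa^2|w|^2)$. In other words, $\kappa w$ is a stereographic coordinate for $\xi/|\xi|$, and the solid angle is $4\kappa^2(1+\kappa^2|w|^2)^{-2}dw$. Let $\ell\geq1$. The region $|w|\geq\ell$ has solid angle $\lesssim\tau_-^2\ell^{-2}$. For $|w|\leq\ell$, we have $\e\leq2\ell^2A$. By \eqref{remez}, the cone $\{|D|\leq e^{-\eta\tau_-}\e^{14}\}$ then has solid angle
$$\lesssim\tau_-^2\ell^{-2}+\ell^2\big(\ell^{28}e^{-\eta\tau_-}\big)^{1/28}.$$
This is $O(e^{-c\tau_-})$ for $\ell=e^{\eta\tau_-/140}$. To conclude, note that $\int_0^\infty(1+y)^{-4}y^2dy$ is finite and that the ball $\{y\leq e^{-\eta\tau_-}\}$ has volume $O(e^{-3\eta\tau_-})$.
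\end{proof}

\section{Estimates for the collision operator}\label{sec4}

In this section the point $x$ is fixed. For nonnegative Borel functions $F$ and $H$ on $\PP_x$, let
$$G(F,H)(p):=\int_{\PP_x}\int_{\Sp^2}\s\,F(p')H(q')\one_{\{y(p')\geq y(q')\}}\,d\n\,d\mu(q), \qquad \LL(H)(p):=\int_{\PP_x}\s\,H(q)\,d\mu(q).$$
Thus the first argument of $G$ carries the more energetic particle. Since $\n\mapsto-\n$ exchanges $p'$ and $q'$,
\begin{equation}\label{sym}
\int_{\PP_x}\int_{\Sp^2}\s\,F(p')F(q')\,d\n\,d\mu(q)\leq2G(F,F).
\end{equation}

\begin{Pro}\label{coll}
For $3\leq j\leq k$, we have
\begin{align}
G(F,H)&\lesssim b^{-4}\,y\,W^{-j}\,\|W^jF\|_\infty\,\|W^3H\|_4,\label{coll1}\\
G(H,F)&\lesssim b^{-4}\,y\,W^{-j}\,\|W^{j+2}H\|_4\,\|W^2F\|_\infty,\label{coll2}\\
\LL(H)&\lesssim b^{-4}\,y\,\|W^3H\|_4.\label{coll3}
\end{align}
\end{Pro}
\begin{proof}
The measure $\s\,d\mu(q)$ is Lorentz invariant and homogeneous of degree $4$. Passing to the variable $\xi$ therefore produces the factor $b^{-4}$. We are reduced to the case where the momenta are vectors of $\R^3$, with $y(p)=|p|$ and $d\mu(q)=dq/|q|$. Then
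\begin{equation}\label{kin}
|p|+|q|=|p'|+|q'|, \qquad \s\leq4\min(|p||q|,|p'||q'|).
\end{equation}
Estimate \eqref{coll3} follows from H\"older's inequality, since $W^{-3}\in L^{4/3}$.

For the other two, we use a representation of Carleman type \cite{Carleman}. Let $\Phi(p',q')\geq0$. A computation in the center of momentum frame shows that
$$\int_{\Sp^2}\Phi\,d\n=2\iint\Phi\,\delta(p+q-p'-q')\,\delta(|p|+|q|-|p'|-|q'|)\,\frac{dp'}{|p'|}\frac{dq'}{|q'|}.$$
We integrate against $dq/|q|$ and we use the first Dirac mass to set $q=p'-(p-q')$. For fixed $q'\neq p$, we describe $p'$ by $\alpha:=|p'|$, $\alpha':=|p'-(p-q')|$ and its angle $\phi$ around the axis $p-q'$. In these bipolar coordinates, $dp'/(\alpha\alpha')=d\alpha\,d\alpha'd\phi/|p-q'|$, and the second Dirac mass removes $\alpha'$. If $\Phi$ only depends on $(|p'|,q')$, we get
\begin{equation}\label{carl}
\iint\Phi(|p'|,q')\,d\n\,\frac{dq}{|q|}\leq4\pi\int_{\R^3}\int_0^\infty\Phi(\alpha,q')\,\frac{d\alpha\,dq'}{|q'|\,|p-q'|}.
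\end{equation}

Consider \eqref{coll1}, with $F\leq W^{-j}$. If $\alpha=|p'|\geq|q'|$, then \eqref{kin} gives $|p|,|q|\leq2\alpha$. Hence
$$\alpha\geq\frac{|p|+|q'|}{3} \qquad\text{and}\qquad \s\leq8\alpha\min(|p|,|q'|)\leq16\,\alpha\,\frac{|p||q'|}{|p-q'|}.$$
Integrating in $\alpha$ in \eqref{carl}, we find
\begin{align*}
G(F,H)(p)&\lesssim|p|\int_{\R^3}H(q')\,\frac{(1+|p|+|q'|)^{2-j}}{|p-q'|^2}\,dq'\\
&\lesssim|p|\,W(p)^{-j}\int_{\R^3}H(q')\Big(1+\frac{W(q')^2}{|p-q'|^2}\Big)dq',
\end{align*}
where we used $1+|p|+|q'|\leq2W(q')+|p-q'|$.

Consider now \eqref{coll2}, with $F\leq W^{-2}$. After exchanging $p'$ and $q'$, we have to integrate $\s F(p')H(q')$ over $\{|q'|\geq|p'|\}$. There, $|q'|\geq|p|/2$ and $\s\leq8|p||q'|$. So \eqref{carl} gives
$$G(H,F)(p)\lesssim|p|\int_{|q'|\geq|p|/2}\frac{H(q')}{|p-q'|}\,dq'\lesssim|p|\,W(p)^{-j}\int_{\R^3}\frac{(W^jH)(q')}{|p-q'|}\,dq'.$$
In both cases we conclude by H\"older's inequality. Indeed, $W^{-1}|p-\cdot|^{-2}$ and $W^{-2}|p-\cdot|^{-1}$ are bounded in $L^{4/3}(\R^3)$ uniformly in $p$: they are at most $|p-\cdot|^{-2}$ on the unit ball centered at $p$, and at most $W^{-3}+|p-\cdot|^{-3}$ outside of it.
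\end{proof}

\begin{Rq}\label{lab}
The proof only uses the frame \eqref{defxi}. It remains valid if $\tau_-$ and $\tau_+$ are replaced by $1$, in which case $y=\e$ and $b\sim1$.
\end{Rq}

\section{Proof of Theorem \ref{th1}}\label{sec5}

\subsection{The majorant}

We define a positive function $h\leq1$ on $\PP$ by
$$h:=\min\big(\lambda^kW^{-k},\,1\big)\quad\text{on }\BB, \qquad\qquad h:=\min\big(\lambda^kW^{-k},\,\tau_-^{-2}W^{-n}\big)\quad\text{on }\PP\setminus\BB.$$
Then $h\leq h_1+h_2$, where $h_1:=\tau_-^{-2}W^{-n}$ and $h_2:=\lambda^kW^{-k}\one_\BB$. Since $k=n+3$ and $\lambda\lesssim\tau_-^2$, Proposition \ref{small} implies
\begin{equation}\label{norms}
\|W^{n+2}h_2\|_4\lesssim e^{-c\tau_-}, \qquad \|W^3h\|_4\lesssim\tau_-^{-2}.
\end{equation}

\begin{Lem}\label{sources}
On $\PP$, we have
$$\frac{\LL(h)}{p^t}\lesssim\frac1{\tau_+^2}, \qquad \frac{G(h,h)}{p^t}\lesssim\frac{\min(\lambda^kW^{-k},1)}{\tau_+^2}, \qquad \frac{G(h,h)}{p^t}\lesssim\frac{z^2\,W^{-n}}{\tau_-^8\,\tau_+^4}.$$
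\end{Lem}
\begin{proof}
Note that $b^{-4}y/p^t\sim z^2\tau_-^{-4}\tau_+^{-4}\lesssim\tau_+^{-2}$. The first estimate then follows from \eqref{coll3} and \eqref{norms}. For the third one, we apply \eqref{coll1} to $G(h_1,h)$ and \eqref{coll2} to $G(h_2,h)$, both with $j=n$. This gives
\begin{equation}\label{Ghh}
G(h,h)\lesssim b^{-4}yW^{-n}\big(\tau_-^{-4}+e^{-c\tau_-}\lambda^k\big)\lesssim b^{-4}yW^{-n}\tau_-^{-4}.
\end{equation}
In particular $G(h,h)/p^t\lesssim\tau_+^{-2}$. The rest of the second estimate is \eqref{coll1} with $j=k$ and $F=H=h$.
\end{proof}

We can now show that Duhamel's formula reproduces $h$.

\begin{Pro}\label{key}
Along every null geodesic and for all $t\geq0$,
$$(z^{-2}W^{-k})(0)\lesssim h(t), \qquad \int_0^t\frac{G(h,h)}{p^t}\,ds\lesssim h(t), \qquad \int_0^t\frac{\LL(h)}{p^t}\,ds\lesssim1.$$
\end{Pro}
\begin{proof}
Since $\tau_+(s)\geq1+s$, Lemma \ref{sources} gives the last estimate. Together with Proposition \ref{mono1}, it also shows that the first two left hand sides are $\lesssim\min(\lambda^kW^{-k},1)(t)$.

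Assume now that the geodesic is not in $\BB$ at time $t$. As $\tau_-\lesssim z$, it is enough to bound these two quantities by $(z^{-2}W^{-n})(t)$. For the first one, apply Proposition \ref{mono2} with $s=0$. For the second one, the same proposition and Lemma \ref{sources} give
$$\int_0^t\frac{G(h,h)}{p^t}\,ds\lesssim(z^{-2}W^{-n})(t)\int_0^t\frac{z^4}{\tau_-^8\tau_+^4}\,ds.$$
By \eqref{taus}, the definition of $z$ and Lemma \ref{basic},
$$\frac{z^4}{\tau_-^8\tau_+^4}\lesssim\frac{z^2}{\tau_-^8\tau_+^2}\leq\frac1{\tau_+^2}+\frac1{\tau_-^8}\frac{\Ab}{\e}\lesssim\frac1{(1+s)^2}+\frac1{(1+u^2)^4}\frac{du}{ds}.$$
The last integral is therefore bounded.
\end{proof}

\subsection{Existence and uniqueness}

For $0<\delta\leq1/2$, let $\mathcal X_\delta$ be the set of the continuous functions on $\PP$ such that $0\leq f\leq\delta h$. It is complete for the distance given by $\|f\|:=\sup_\PP|f|/h$. For $f\in\mathcal X_\delta$, we define, along each null geodesic,
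\begin{equation}\label{duhamel}
\mathcal T f(t):=f_0\,J(0,t)+\int_0^tJ(s,t)\,\frac{Q^+(f)}{p^t}(s)\,ds, \qquad J(s,t):=\exp\Big(-\int_s^t\frac{\nu(f)}{p^t}\,ds'\Big).
\end{equation}
We have $Q^+(f)\geq0$ and $\nu(f)\geq0$, so that $\mathcal Tf\geq0$ and $J\leq1$. Locally uniformly in $(x,p)$, both $f(q)$ and $f(p')f(q')$ are $O((1+\e(q))^{-k})$. By dominated convergence, $Q^+(f)$ and $\nu(f)$ are continuous, and so is $\mathcal Tf$.

Let $f,\tilde f\in\mathcal X_\delta$. Using $h\leq1$ and \eqref{sym}, we get
\begin{align*}
Q^+(f)&\lesssim\delta^2G(h,h), & |Q^+(f)-Q^+(\tilde f)|&\lesssim\delta\,\|f-\tilde f\|\,G(h,h),\\
\nu(f)&\lesssim\delta\,\LL(h), & |\nu(f)-\nu(\tilde f)|&\lesssim\|f-\tilde f\|\,\LL(h).
\end{align*}
At $t=0$ we have $\tau_-\sim\tau_+\sim z\sim r$, so \eqref{data} gives $f_0\lesssim\epsilon z^{-2}W^{-k}$. Proposition \ref{key} then yields
$$\|\mathcal Tf\|\leq C(\epsilon+\delta^2), \qquad \|\mathcal Tf-\mathcal T\tilde f\|\leq C(\epsilon+\delta)\|f-\tilde f\|.$$
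If $\delta=2C\epsilon$ and $\epsilon$ is small enough, $\mathcal T$ is a contraction of $\mathcal X_\delta$. Its fixed point $f$ is a global solution of \eqref{Bol}. Reducing $\epsilon_0$, we also have $J\geq1/2$. Hence
\begin{equation}\label{bounds}
0\leq f\lesssim\epsilon h, \qquad\text{and}\qquad f(t)\geq\tfrac12f(s)\quad\text{for }0\leq s\leq t\text{ along every null geodesic.}
\end{equation}
Since $\e\leq y$ and $u\leq t$, the function $(1+\e)^kf$ is bounded on bounded time intervals.

Let $\tilde f$ be another solution with the same data, such that $(1+\e)^4\tilde f$ is bounded for $t\leq T$. Let $m(s)$ be the supremum of $(1+\e)^4|f-\tilde f|$ on $\{t=s\}$. We apply \eqref{coll1} with $j=4$ and \eqref{coll3} to $F=H=(1+\e)^{-4}$, in the form given by Remark \ref{lab}. This shows that the right hand sides of \eqref{Bol} for $f$ and $\tilde f$ differ by at most $C_T\,m(t)\,\e(1+\e)^{-4}$. Thus $m(t)\leq C_T\int_0^tm(s)ds$, and $m=0$ by Gr\"onwall's lemma.

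\subsection{Decay of the velocity averages and scattering}

Let $l:=i+j\leq k-6=n-3$. Since $A\leq\tau_-^{-2}y$ and $\Ab\leq\tau_+^{-2}y$, \eqref{measure} and \eqref{bounds} give
$$\int_{\PP_x}A^i\Ab^jf\,d\mu\lesssim\frac{\epsilon}{\tau_-^{2+2i}\tau_+^{2+2j}}\int_{\R^3}y^{l-1}(h_1+h_2)\,d\xi.$$
The integral of $y^{l-1}h_1$ is $O(\tau_-^{-2})$. By \eqref{norms},
\begin{equation}\label{badmoment}
\int_{\R^3}y^{l-1}h_2\,d\xi\leq\|y^{l-1}W^{-n-2}\|_{L^{4/3}}\,\|W^{n+2}h_2\|_4\lesssim e^{-c\tau_-}.
\end{equation}
This proves \eqref{decay}. Finally, Lemma \ref{sources} shows that, along every null geodesic,
\begin{equation}\label{dfdt}
\Big|\frac{df}{dt}\Big|\lesssim\frac{\epsilon^2}{(1+t)^2}.
\end{equation}
We define $f_\infty$ as the value of $f$ where the geodesic crosses the horizon, or as the limit of $f$ when $t\to\infty$ if it never does. Integrating \eqref{dfdt} ends the proof of Theorem \ref{th1}.

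\section{Proof of Theorem \ref{th2}}\label{sec6}

In this section, constants may also depend on the spatial point and on the geodesic under consideration.

We first record how geodesics behave near infinity. Suppose that $E>0$ and $\sqrt K\leq C_1E$. Then $P=r^2E+O(E)$, and $|\dot r|=r^2E+O(E)$ for large $r$, by \eqref{radial}. Recall that $B=P-\dot r$, $\Delta A=P+\dot r$ and $AB=K$. On an outgoing branch, we find that $A\to2E$ and that $B$ is bounded. On an ingoing branch, we find for large $r$, using \eqref{ham},
\begin{equation}\label{ingoing}
\Ab=2E+O(Er^{-2}), \qquad A=O(Er^{-2}), \qquad \Big|\frac{dv}{dr}\Big|+\Big|\frac{d\omega}{dr}\Big|=O(r^{-2}),
\end{equation}
with constants depending only on $C_1$. By Lemma \ref{far}, a geodesic belongs to $\PP_{\rm in}$ if and only if $r>R_0$ and $\dot r<0$ at some time. Otherwise, it satisfies $r\leq R_0$ at all sufficiently early times. It follows that $\PP_{\rm in}$ is open and, by \eqref{ingoing}, that $\omega_{\rm in}$ is well defined and continuous on it.

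\subsection{The gain term at null infinity}

Let $\rho:=1/r$. We write
$$Q^+(f)=(1+\vartheta f)\,b^{-4}\,\widehat Q(u,\rho,\omega,\xi),$$
which defines $\widehat Q\geq0$. By \eqref{Ghh}, $\widehat Q$ is bounded.

\begin{Lem}\label{scri}
In the variables $(u,\rho,\omega,\xi)$, the function $\widehat Q$ extends continuously to $\{\rho=0,\ \xi\neq0\}$. Under the assumptions of the second part of Theorem \ref{th2}, there exists $(u_1,\omega_1)$ such that $\widehat Q(u_1,0,\omega_1,\xi)>0$ for all small $\xi\neq0$.
\end{Lem}
\begin{proof}
On $\{A>0\}$, we use the coordinates $(u,\rho,\omega,A,\slashed p)$. We claim that $\Sigma\mathbf X$ extends smoothly to $\rho=0$. By \eqref{shell}, $B=|\slashed p|^2/A$ and $E$ are smooth up to $\rho=0$, where $2E=A$. Hence $\dot u$ and $\dot A=A\big(\rho^{-1}(2E-A)+A\big)$ are smooth. The angular variables follow the Hamiltonian $\frac12K+aLA$, which does not involve $r$. Finally, $\dot\rho=-\frac12\rho^2(\Delta A-B)$ is smooth, and equals $-A/2\neq0$ at $\rho=0$.

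The flow is thus transversal to $\{\rho=0\}$. By \eqref{dfdt}, $f$ converges along its lines as $\rho\to0$, locally uniformly. So $f$ extends continuously to $\{\rho=0,\ A>0\}$. Since $\tau_+/r\to2$ for bounded $u$, the change of variables
$$(A,w)\mapsto\xi=\tau_-^2A\,(2\kappa w,1-\kappa^2|w|^2), \qquad w=\slashed p/A, \qquad \kappa=\tau_+/(r\tau_-),$$
and its inverse are continuous up to $\rho=0$. Therefore $f$ is continuous in $(u,\rho,\omega,\xi)$ up to $\rho=0$, as long as $\xi$ is not on the half-line $\{0\}\times\R_-$.

Now $\widehat Q$ is the integral of $\s\,\sigma(b^{-2}\s,\Theta)f(p')f(q')(1+\vartheta f(q))$, where all the momenta, $\s$ and $d\mu$ are computed in the variable $\xi$. For almost every $(q,\n)$, the vectors $q$, $p'$ and $q'$ avoid this half-line. Moreover $b^{-2}\to0$ as $\rho\to0$, and $f\lesssim\lambda^k(1+|\xi|)^{-k}$. The first claim follows by dominated convergence.

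Suppose that $f_0>0$ at the initial point of an escaping geodesic. Along it, $A\to2E>0$, $|\slashed p|$ is constant and $du/dr=O(r^{-2})$. It thus reaches $\{\rho=0,\ A>0\}$, at a point $(u_1,0,\omega_1,\xi_1)$. By \eqref{bounds}, $f(u_1,0,\omega_1,\cdot)>0$ near $\xi_1$. Let $\xi\neq0$ be small, let $q$ be close to $2\xi_1$ and not parallel to $\xi$, and let $\n$ be orthogonal to $\xi+q$. The corresponding collision has
$$p',q'=\tfrac12(\xi+q)\pm\tfrac12\sqrt\s\,\n, \qquad 0<\s\leq4|\xi||q|,$$
so that $p'$ and $q'$ are close to $\xi_1$. As $\sigma(0,\cdot)>0$, the integrand is positive on an open set.
\end{proof}

We can now define the profile of the tail,
\begin{equation}\label{defPsi}
\Psi(E,\omega):=\frac1{32E}\int_\R\widehat Q\big(u,0,\omega,(0,-2E)\big)\,\frac{du}{(1+u^2)^2}.
\end{equation}
It is continuous on $(0,\infty)\times\Sp^2$ by Lemma \ref{scri}.

\subsection{The limit of the rescaled solution}

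\begin{Pro}\label{limit}
Fix $(r_0,\omega_0)$ with $r_0\geq r_+$, and a future directed null vector $p$ at this point with $D(p)\neq0$. Then
$$\lim_{t\to\infty}t^2f(t,r_0,\omega_0,t^{-2}p)=f_{\rm st}(r_0,\omega_0,p).$$
\end{Pro}
\begin{proof}
Let $\gamma$ be the null geodesic, defined for nonpositive times, which ends at $(r_0,\omega_0,p)$ at time $0$. The geodesic $\gamma_t$ which ends at $(t,r_0,\omega_0,t^{-2}p)$ is obtained by translating $\gamma$ in time and multiplying its momentum by $t^{-2}$. At its endpoint, $y\sim1$ and $|D|/\e^{14}$ does not depend on $t$. So this endpoint is not in $\BB$ for large $t$. By \eqref{bounds}, $f=O(t^{-2})$ on the whole of $\gamma_t$. We evaluate \eqref{duhamel} on $\gamma_t$, distinguishing two cases.

\smallskip
\emph{Case 1: $p\notin\PP_{\rm in}$.} Then $r$ is bounded on $\gamma$, and $r\leq R_0$ at early times. As $D\neq0$, Proposition \ref{dicho} shows that $\e$ grows exponentially towards the past along $\gamma$. On $\gamma_t$, we then have $W(s)\gtrsim t^{-2}e^{c_0t/2}$ for $0\leq s\leq t/2$, whereas $\tau_-\sim\tau_+\sim z\sim t$ for $t/2\leq s\leq t$. By \eqref{data} and the last estimate of Lemma \ref{sources}, $f=O(t^{-9})$ at the endpoint, and the limit is $0$.

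\smallskip
\emph{Case 2: $p\in\PP_{\rm in}$.} By \eqref{ingoing}, $v=t+O(1)$ on the whole of $\gamma_t$. In particular, $\gamma_t$ meets the initial hypersurface at $r=t+O(1)$, so that the contribution of $f_0$ is $o(t^{-2})$. In the integral term, we use $u$ as a variable. Since $ds/p^t=\Sigma\,du/\dot u$, we get
$$t^2f(t,r_0,\omega_0,t^{-2}p)=o(1)+\int J\,(1+\vartheta f)\,\frac{t^4}{b^4}\,\widehat Q\ \Big(\frac{\Sigma}{\dot u}\Big)_{\!\gamma}\,du.$$
Here the last factor is evaluated at the corresponding point of the unscaled geodesic $\gamma$, and the interval of integration tends to $\R$. By \eqref{ingoing}, $\Sigma/\dot u$ is bounded on $\gamma$ and tends to $1/(2E)$ in the past, where $E=E(p)$. The integrand is thus $O(\tau_-^{-4})$, uniformly in $t$.

Fix $u$ and let $t\to\infty$. At the corresponding point of $\gamma_t$, both the radius and the time $s$ are equivalent to $t/2$. By Lemma \ref{sources}, \eqref{defxi} and \eqref{ingoing},
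$$J(s,t)\to1, \qquad \frac{t^4}{b^4}\to\frac1{16\tau_-^4}, \qquad \omega\to\omega_{\rm in}(p), \qquad \xi\to(0,-2E).$$
Lemma \ref{scri} and dominated convergence give the limit $\Psi(E,\omega_{\rm in}(p))$.
\end{proof}

\subsection{End of the proof}

Fix $(r_0,\omega_0)$ and let $M(p)$ be a homogeneous polynomial of degree $l\in\{1,2\}$ in $p$. Rescaling the momentum, we have
$$t^{6+2l}\int M(p)\,f(t,r_0,\omega_0,p)\,d\mu(p)=\int M(p)\,t^2f(t,r_0,\omega_0,t^{-2}p)\,d\mu(p).$$
By \eqref{badmoment}, the contribution of $\BB$ tends to $0$. Outside of $\BB$, \eqref{bounds} gives $t^2f(t,r_0,\omega_0,t^{-2}p)\lesssim(1+\e(p))^{-n}$, and $\e^l(1+\e)^{-n}$ is integrable for $d\mu$ since $n\geq5$. Propositions \ref{small} and \ref{limit}, together with dominated convergence, then prove the first part of Theorem \ref{th2}.

We turn to the second part. By Lemma \ref{scri} and \eqref{defPsi}, there are $E_1>0$ and a neighborhood $\Omega$ of $\omega_1$ such that $\Psi(E_1,\cdot)>0$ on $\Omega$. Fix a point $x=(0,r_0,\omega_0)$. It is enough to find $p\in\PP_x\cap\PP_{\rm in}$ with $\omega_{\rm in}(p)\in\Omega$. Indeed, after rescaling $p$, we then have $f_{\rm st}>0$ on an open subset of $\PP_x$, so that $N^t[f_{\rm st}]>0$ and $T^{tt}[f_{\rm st}]>0$.

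Let $R_1:=\max(R_0,r_0)$. For large $R>R_1$, consider the timelike line $\Gamma:=\{r=R,\ \omega=\omega_1\}$. Its points with $t>0$ are not in the causal past $J^-(x)$. Its sufficiently early points are: starting from $x$, one can follow $\partial_r$ to the past up to $r=R$, and then move slowly on this sphere. The set $J^-(x)$ is closed by the limit curve lemma, since past directed causal curves stay in $\{r\geq r_+\}$ and satisfy $|dr/dt|+|d\omega/dt|\lesssim1$. Hence $\Gamma$ has a last point $x'$ in $J^-(x)$. No timelike curve joins $x'$ to $x$, so a null geodesic does \cite[Proposition 4.5.10]{HE}.

After leaving $x'$, this geodesic reaches $r=R_1$. There $E\sim\e$, so that $\sqrt K\leq CR_1E$ with $C$ independent of $R$. By Lemma \ref{far}, the geodesic is ingoing at $x'$ and at all earlier times. It then belongs to $\PP_{\rm in}$, and \eqref{ingoing} shows that $\omega_{\rm in}$ is at distance $O(1/R)$ from $\omega_1$. For $R$ large enough, $\omega_{\rm in}\in\Omega$. This ends the proof of Theorem \ref{th2}.

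\end{document}
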